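\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,parskip,geometry}
\newtheorem{theorem}{THEOREM}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sv}{\mathsf{b}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tod}{\stackrel{d}{\rightarrow}}

\begin{document}
\title{\textbf{Critical random forests on high-dimensional graphs}}
\author{Claude}
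\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Martin and Yeo found the scaling limit of the tree sizes in a critical random forest on the complete graph. We prove that this limit is universal. It holds, throughout the critical window, on every transitive graph of large enough degree whose heat kernel decays at least as fast as in some dimension $d>6$. Examples include the hypercube, nearest-neighbour tori of high dimension, spread-out tori above six dimensions, and transitive expanders of large degree. We treat both the uniform forest with a given number of edges and percolation conditioned to be acyclic.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a $D$-regular graph with $N$ vertices. Write $F(G,m)$ for a uniform spanning forest of $G$ with $m$ edges. Write $F(G,\beta)$ for the random spanning forest with law $(\beta/D)^{|F|}/Z(\beta)$, where $|F|$ is the number of edges. This is percolation with parameter $p=\beta/(D+\beta)$ conditioned to be acyclic, also called the \emph{arboreal gas}. Let $\cC(F)$ be the non-increasing sequence of tree sizes of $F$, padded with zeros.

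On the complete graph, {\L}uczak and Pittel \cite{LP} located the critical window, and Martin and Yeo \cite{MY} proved the following analogue of Aldous's theorem \cite{A97} for random graphs.

\begin{prop}[\cite{MY}]\label{MY}
Fix $\lambda\in\R$. Let $F$ be percolation on $K_N$ with $p=N^{-1}+(\lambda+o(1))N^{-4/3}$, conditioned to be acyclic. Then $N^{-2/3}\cC(F)\tod\cC^\lambda$ in $\ell^2$, where $\cC^\lambda$ is the ordered sequence of excursion lengths of a reflected diffusion whose drift depends on time and position.
\end{prop}

They also treated $F(K_N,m)$, and Contat and Curien \cite{CC} later described $\cC^\lambda$ through the jumps of a conditioned stable process. Both arguments rely on the enumeration of forests in $K_N$.

For ordinary percolation the mean-field picture is known to extend much further. Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS} found the window on high-dimensional graphs. Aldous's limit was obtained on the hypercube by Blanc-Renaudie, Broutin and Nachmias \cite{BBN}, and on high-dimensional tori by Blanc-Renaudie and Nachmias \cite{BN}. For forests, there is no percolation on $\Z^2$ \cite{BCHS}, there is a percolating phase in three or more dimensions \cite{BCH}, and the wired regular tree is solvable \cite{Easo,RX}. The upper critical dimension is predicted to be six (see \cite{BH}). We know of no previous result on the critical window for tori, hypercubes or general expanders. Two obstacles are that monotonicity in $\beta$ is not known, and that on a graph of bounded degree with many short cycles the conditioning has exponentially small probability.

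In this paper we prove the limit theorem for a general class of high-dimensional graphs.

\subsection{Definition of the scaling functions}
Let $\Ai$ be the Airy function and $u=-\Ai'/\Ai$. For $\lambda\in\R$, $t\ge0$ and $z=t+\lambda^2/4$, put
\[
\bar\chi(\lambda)=\frac1{u(\lambda^2/4)-\lambda/2},\qquad
\Psi_\lambda(t)=\bar\chi(\lambda)\,e^{\lambda t/2}\frac{\Ai(z)}{\Ai(\lambda^2/4)}\big(u(z)-\lambda/2\big),
\]
\[
\Theta(\lambda,z)=u'(z)+\frac{u'(z)^2}{(u(z)-\lambda/2)^2}-\frac{u''(z)}{u(z)-\lambda/2}.
\]

\begin{lemma}\label{airy}
\begin{itemize}
\item[(i)] $\bar\chi$ is an increasing bijection $\R\to(0,\infty)$, and $\bar\chi(\lambda)\sim1/|\lambda|$ as $\lambda\to-\infty$.
\item[(ii)] $\Psi_\lambda$ is the only integrable solution of $\Psi'(t)=\lambda\Psi(t)-t\int_t^\infty\Psi$ with $\Psi(0)=1$. Its integral is $\bar\chi(\lambda)$, and $-(\log\Psi_\lambda)''(t)=\Theta(\lambda,z)$.
\item[(iii)] For fixed $z>0$, $\Theta(\lambda,z)$ is strictly increasing in $\lambda<2u(z)$. For $t>0$ and $z=t+\lambda^2/4$ we have $0\le\Theta(\lambda,z)-u'(z)\le3t^{-2}$. Also $u'(z)<\frac12z^{-1/2}$, and $u'(z)=\frac12z^{-1/2}+O(z^{-2})$ as $z\to\infty$.
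\end{itemize}
\end{lemma}

The proof is in Section \ref{secairy}.

\subsection{Main results}
Let $P$ be the transition matrix of simple random walk on $G$. Given $d>6$ and $C_0<\infty$, let $\mathcal G(d,C_0)$ be the class of finite simple vertex-transitive graphs such that
\begin{equation}\label{H}
e^{-t(\Id-P)}(x,x)\le\frac1N+C_0t^{-d/2}\qquad\text{for all }t>0.
\end{equation}
Fix a vertex $o$, and let $\chi=\chi(\beta)$ be the expected size of the tree containing $o$ in $F(G,\beta)$.

\begin{theorem}\label{thmm}
For every $d>6$ and $C_0<\infty$ there is $D_0$ with the following property. For any sequence of graphs $G\in\mathcal G(d,C_0)$ with degrees $D\ge D_0$ and $N\to\infty$, there are numbers $m_c=m_c(G)$, $v_N$ and $\kappa_N$ such that, for every $\lambda\in\R$ and all integers $m=m_c+\frac12(\lambda+o(1))v_NN^{2/3}$,
\[
\kappa_NN^{-2/3}\,\cC(F(G,m))\tod\cC^\lambda\quad\text{in }\ell^2.
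\]
\end{theorem}

\begin{theorem}\label{thmb}
In the same setting there are numbers $\beta_c=\beta_c(G)$ and $w_N$ such that, for every $\lambda\in\R$ and $\beta=\beta_c\big(1+(\lambda+o(1))w_NN^{-1/3}\big)$,
\[
\kappa_NN^{-2/3}\,\cC(F(G,\beta))\tod\cC^\lambda\quad\text{in }\ell^2,\qquad
\kappa_N^2N^{-1/3}\chi(\beta)\to\bar\chi(\lambda).
\]
Each of $\kappa_N$, $v_N$, $w_N$, $\beta_c$ and $2m_c/N$ is within $CD^{-c}+o(1)$ of $1$, where $C,c>0$ depend only on $d$ and $C_0$.
\end{theorem}

When $D\to\infty$, as on the hypercube, we may therefore take $\kappa_N=v_N=w_N=1$. We prove Theorem \ref{thmb} first and deduce Theorem \ref{thmm} from it.

\subsection{Skeletons}
On a general graph the stack size in an exploration is not Markov. We study instead the subforest spanned by finitely many vertices. As in \cite{MY}, a set $A\subseteq V$ is \emph{separated} if its vertices lie in distinct trees. Let $\rho(A)$ be the probability of this event in $F=F(G,\beta)$. For a subgraph $H$ put $B(H)=(\beta/D)^{|E(H)|}$ and $\rho(H)=\rho(V(H))$. If $H$ is a forest, then
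\begin{equation}\label{skel}
\Prob(H\subseteq F,\text{ and the components of $H$ lie in distinct trees})=B(H)\rho(H),
\end{equation}
since deleting $E(H)$ is a bijection from this event to the event that $V(H)$ is separated. In particular, the probability that $x$ and $y$ are connected is $\tau(x,y)=\sum_\gamma B(\gamma)\rho(\gamma)$, summed over self-avoiding paths from $x$ to $y$.

A \emph{shape} $\fs$ is a finite forest with degrees in $\{1,2,3\}$. Give its edges durations $\mathbf t=(t_e)$. We embed $\fs$ in $G$ by placing one vertex of each component according to counting measure, and running a rate-one random walk for time $t_e$ along each edge $e$. The embedding is \emph{proper} if each trajectory is self-avoiding and any two trajectories meet only at the image of a common endpoint. A proper embedding has weight $\beta^{\#\text{jumps}}\rho(\text{range})$, and other embeddings have weight zero. Let $W_\fs(\mathbf t)$ be the total weight divided by $N^{r}$, where $r$ is the number of components of $\fs$. For a single edge we write $f(t)$.

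We may assume that $d\le7$. Fix $\delta\in(0,\frac12)$ such that $\alpha:=\frac d2\log_2(2-2\delta)>3$, and put $\eps=D^{-(\alpha-3)/\alpha}$. Let $\beta_K$ be the smallest $\beta$ with $\chi(\beta)=KN^{1/3}$. We mostly work in the range
\begin{equation}\label{range}
\beta\le\beta_K,\qquad\chi(\beta)\ge N^{1/3}/K,
\end{equation}
with $K\ge1$ arbitrary but fixed.

\begin{theorem}\label{glue}
Under \eqref{range} there are numbers $\kappa_2,\kappa_3=1+O(\sqrt\eps)+o(1)$, depending on $G$ and $\beta$, with the following property. If $\fs$ has $n$ edges, $b$ vertices of degree three and none of degree two, then
\[
W_\fs(\mathbf t)=\kappa_3^{\,b}\,\kappa_2^{1-n}f\Big(\sum_et_e\Big)+o(1),
\]
uniformly for $t_e/N^{1/3}$ in compact subsets of $(0,\infty)$.
\end{theorem}

The idea is that a piece of path can be much longer than the mixing time and still too short to feel the rest of the skeleton. Resampling such pieces detaches the edges at a vertex, at the cost of a local constant. The theorem expresses all moments of the tree sizes through the one function $f$. Two opposite Cauchy--Schwarz inequalities then force the limit of $f$ to be some $\Psi_\lambda$, and a convexity argument shows that $\lambda$ is affine in $\beta$.

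\subsection{Discussion}
\subsubsection{Examples}
Condition \eqref{H} holds whenever the spectral gap is bounded below, so complete graphs and transitive expanders of large degree are covered. It also holds for the torus $\Z_n^k$, $k>6$, with edges between points at $\ell^\infty$-distance at most $R<n/2$. There the eigenvalue of $\Id-P$ at frequency $\theta\in[-\pi,\pi]^k$ is at least $c|\theta|^2$ uniformly in $R$, so it is enough to take $R$ large.

For the nearest-neighbour torus $\Z_n^k$, \eqref{H} holds with $d=7$ uniformly in $k\ge7$ and $n\ge2$. The case $n=2$ is the hypercube. Indeed the left side of \eqref{H} is $r(t/k)^k$, where $r$ is the return probability on $\Z_n$. For $s\le1$ we have $r(s)\le e^{-cs}$. For $s\ge1$ we have $r(s)\le e^{-c}$, and so
\[
r(s)^k-n^{-k}\le kr(s)^{k-7}\big(r(s)^7-n^{-7}\big)\le Cke^{-ck}s^{-7/2}\le C'(ks)^{-7/2}.
\]

\subsubsection{Related methods}
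Section \ref{secsep} represents $\rho$ by a hard-core gas with negative activities, and uses the positivity argument of Shearer \cite{Sh} and Scott and Sokal \cite{SS}. The resulting inequality \eqref{sub} is a form of negative correlation for adjacent edges. That property was recently proved by Purbhoo \cite{Pu} and by Bencs, Borb\'enyi and Csikv\'ari \cite{BBC}; see also Leake and Li \cite{LL} for the underlying stability. The paper \cite{BBC} uses a negative-activity polymer representation of the random-cluster model, and studies the polynomial in \eqref{field}. Our path weights resemble Helmuth's loop-weighted walk \cite{He}.

The induction over scales in Section \ref{secboot}, which accepts a small loss in the exponent, is in the spirit of Duminil-Copin, Markar, Panis and Slade \cite{DMPS}. Cutting paths into blocks slightly longer than the mixing time follows Peres and Revelle \cite{PR}. The Rayleigh variables in Section \ref{secmom} are the distances in Aldous's continuum random tree \cite{A93}.

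\subsubsection{What remains open}
The condition $d>6$ matches the predicted upper critical dimension. The condition $D\ge D_0$ should be unnecessary, but we cannot remove it, so we do not reach the nearest-neighbour torus in dimension seven. When $D$ is bounded we do not prove that $\kappa_N$, $v_N$ and $w_N$ converge. We also do not prove that the window on $\Z_n^k$ contains a critical point of $\Z^k$, and we make no claim about $\beta$ above the window.

\subsection{Plan of the paper}
Section \ref{secglue} proves Theorem \ref{glue}, and Section \ref{secsizes} deduces Theorem \ref{thmb}. Two longer estimates used there are proved in Section \ref{seccalc}. Section \ref{secairy} proves Lemma \ref{airy}, and Section \ref{seclift} proves Theorem \ref{thmm}.

Constants $C,c$, and those in $O(\eps)$ and $O(\sqrt\eps)$, depend only on $d$ and $C_0$. Other implicit constants, including those in $\lesssim$, may also depend on $K$ and on other fixed parameters. Throughout, $D_0$ is large and $N\to\infty$.

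\section{Convergence of the skeleton weights}\label{secglue}
\subsection{Separation probabilities}\label{secsep}
A \emph{polymer} $\omega$ is either an edge of $G$ (a \emph{dimer}) or an oriented cycle of length at least two. Each edge gives one cycle of length two. Let $|\omega|$ be the number of vertices, let $a(\omega)$ be the number of edges counted with multiplicity, and put $B(\omega)=(\beta/D)^{a(\omega)}$. A \emph{cluster} is a non-empty finite multiset of polymers. We write $\sa$ and $\sv$ for the sums of $a(\omega)$ and $|\omega|$ over the cluster. A cluster \emph{hits} $A$ if one of its polymers meets $A$. We write $\nu[\cdot]$ for integration against a measure $\nu$.

\begin{lemma}\label{cluster}
For $x\notin A$,
\begin{equation}\label{rec}
(1+\beta)\rho(A\cup x)=\rho(A)+\sum_{\omega\ni x,\ \omega\cap A=\emptyset}B(\omega)\rho(A\cup\omega).
\end{equation}
There are coefficients $\varpi\ge0$ on clusters, depending only on $G$, such that the measure $\nu_{\beta,h}=\varpi\,\beta^{\sa}(1+\beta+h)^{-\sv}$ is finite for all $\beta>0$ and $h\ge0$. With $\nu=\nu_\beta=\nu_{\beta,0}$,
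\begin{gather}
\log\rho(A)=-|A|\log(1+\beta)+\nu(\text{hit }A),\label{cap}\\
\log\Big(Z(\beta)\,\E\prod_{T}(1+h|T|)\Big)=N\log(1+\beta+h)-\nu_{\beta,h}[1],\label{field}
\end{gather}
where $T$ runs over the trees of $F$ and $|T|$ counts vertices.
\end{lemma}

\begin{proof}
For each neighbour $y$ of $x$, split the event that $A\cup x$ is separated according to whether $y$ is connected to $A$, to $x$, or to neither. Multiply by $\beta/D$, sum over $y$, and use \eqref{skel}. The first case gives the probability that $A$ is separated and $x$ is connected to $A$, which is $\rho(A)-\rho(A\cup x)$. The second gives the cycles in \eqref{rec}, and the third gives the dimers. This proves \eqref{rec}.

Put $\Xi(S)=Z(\beta)\rho(V\setminus S)(1+\beta)^{-|S|}>0$ and $z_\omega=B(\omega)(1+\beta)^{-|\omega|}$. Then $\Xi(\emptyset)=1$, and \eqref{rec} says that
\[
\frac{\Xi(S)}{\Xi(S\setminus x)}=1-\sum_{x\in\omega\subseteq S}z_\omega\frac{\Xi(S\setminus\omega)}{\Xi(S\setminus x)}.
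\]
So $\Xi(S)$ is the sum of $\prod(-z_\omega)$ over families of disjoint polymers in $S$. By induction on $|S|$, the ratio $\Xi(S\setminus x)/\Xi(S)$ and its logarithm are convergent power series in $(z_\omega)$ with non-negative coefficients. Indeed the sum above is such a series by induction, and its value is less than $1$. Hence $-\log\Xi(V)$ is such a series too, and we let $\nu$ be the measure formed by its terms. Setting $z_\omega=0$ for the polymers which meet $A$ gives \eqref{cap}.

Finally $\E\prod_T(1+h|T|)=\sum_Ah^{|A|}\rho(A)$. Summing the polymer expansion over $A$ replaces $1+\beta$ by $1+\beta+h$, which gives \eqref{field}.
\end{proof}

The inequalities $\Xi(S)>0$ survive a small increase of the $z_\omega$, so these series may be differentiated term by term. In particular, differentiating \eqref{field} at $h=0$ gives $\nu[\sv]=\beta N$.

Put $I(S,S')=\nu(\text{hit both $S$ and }S')$ and $\tau(S,S')=\sum_{x\in S,y\in S'}\tau(x,y)$. Let $\rho(S\,|\,A)=\rho(S\cup A)/\rho(A)$ if $S\cap A=\emptyset$, and $0$ otherwise. By \eqref{cap}, $I(x,y)=-\log(1-\tau(x,y))$ for $x\ne y$, and for all sets
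\begin{gather}
\rho(S\cup S')\rho(S\cap S')\le\rho(S)\rho(S'),\label{sub}\\
\big(1-\tau(S,A')\big)\rho(S\,|\,A)\le\rho(S\,|\,A\cup A')\le\rho(S\,|\,A).\label{inter}
\end{gather}
For \eqref{inter}, note that when $S$ avoids $A\cup A'$ the ratio $\rho(S\,|\,A\cup A')/\rho(S\,|\,A)$ is
\[
\exp\big(-\nu(\text{hit $S$ and $A'$, but not }A)\big)\ge\prod_{x\in S,\,y\in A'}(1-\tau(x,y)).
\]
For $\beta\le2$ we also have $\rho(x\,|\,A)\ge\frac13$ for $x\notin A$, and hence $I(S,S')\le2\tau(S,S')$.

Since $\rho(x)=1$, inequality \eqref{sub} shows that cutting a skeleton into pieces can only increase its weight. We refer to this simply as \emph{cutting}.

\subsection{Estimates for a single path}
All our kernels on $V$ are non-negative and invariant under automorphisms. We write $|Q|$ for the common row and column sum of $Q$, and $\|Q\|$ for its largest entry. Thus $\|QQ'\|\le\min(|Q|\|Q'\|,\|Q\||Q'|)$.

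Let $c_t(x,y)$ be the total weight of the trajectories of duration $t$ from $x$ to $y$. A self-avoiding path $\gamma$ with $n$ steps contributes $\Poi_t(n)B(\gamma)\rho(\gamma)$, where $\Poi_t(n)=e^{-t}t^n/n!$. The kernel $c_t$ is symmetric, and
\[
|c_t|=f(t),\qquad\int_0^\infty c_t\dd t=\tau,\qquad c_{s+t}\le c_sc_t.
\]
Put $M_t=c_t/f(t)$. A union bound over pairs of positions along the walk gives, for $\beta\le2$,
\begin{equation}\label{short}
1-C(t+t^2)\|P\tau\|\le e^{-(\beta-1)t}f(t)\le1.
\end{equation}
In particular $\chi\le1/(1-\beta)$ for $\beta<1$. Let $t_0=N^{1/\alpha}$ and $t_1=t_0\log N$, both of which are $o(N^{1/3})$.

\begin{prop}\label{boot}
Fix $K\ge1$. For large $N$, uniformly in $\beta\in[\frac12,\beta_K]$:
\begin{itemize}
\item[(i)] $\beta\le1+C\eps+o(1)$, and $f(t)\le1+C\eps+o(1)$ for $t\le t_1$;
\item[(ii)] $\|c_t\|\le Ct^{-\alpha}$ for $t\le t_0$;
\item[(iii)] $f(2t_1)\ge(1-C\eps-o(1))f(t_1)^2$, and $M_{t_1}$ has operator norm at most $1-\delta$ on functions of mean zero;
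\item[(iv)] $f(t)\le C_K\exp(-t/(C_KN^{1/3}))$ for all $t$, with $C_K$ depending on $K$.
\end{itemize}
\end{prop}

We postpone the proof to Section \ref{secboot}. It follows that $\|c_t\|\le Cf(t-t_0)/N$ for $t\ge t_0$. Hence
\begin{equation}\label{split}
\tau=\tau_0+\tau_1,\qquad\tau_0=\int_0^{t_0}c_t\dd t,\qquad|\tau_0|\le2t_0,\qquad\|\tau_1\|\le C\chi/N.
\end{equation}
Cutting at marked jumps shows that the total weight of trajectories $\gamma$ of duration $t$ from $o$, multiplied by $|\gamma|^j$, is $O((1+t)^j)$. Here $|\gamma|$ is the number of vertices. Also $\chi\le\int_0^tf+f(t)\chi$, so that $f(t)\ge1-O(t/\chi)$.

\subsection{Proof of Theorem \ref{glue}}
Let $v$ be a vertex of degree $j\in\{2,3\}$ in a shape $\fs$, and form $\fs'$ by replacing $v$ with $j$ leaves. We will show that
\begin{equation}\label{cutv}
W_\fs(\mathbf t)=\kappa_jW_{\fs'}(\mathbf t)+o(1).
\end{equation}
The theorem follows by applying this at all internal vertices, both of the given shape and of a path subdivided into $n$ edges. (Subdividing a path changes its weight only through trajectories with no jumps, whose weight is exponentially small.)

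\subsubsection*{A transfer operator}
Call a trajectory of duration $t_1$ a \emph{block}. Let $\pi$ be the probability measure on blocks proportional to their weight; its starting point is uniform. For blocks $\gamma_1,\dots,\gamma_j$ with a common endpoint, let $J(\gamma_1,\dots,\gamma_j)=\rho(\bigcup\gamma_i)/\prod\rho(\gamma_i)$ if they meet only there, and $0$ otherwise. By \eqref{cap}, $J\le1$, and $J$ for three blocks is at least the product of the values for the three pairs. So by Proposition \ref{boot}(iii), $1-J$ has mean at most $\eps':=C\eps+o(1)$ when the blocks are independent given their common endpoint.

Let $\cT$ be the operator on $L^2(\pi)$ with kernel
\[
\cT(\gamma',\gamma)=N\,\mathbf 1\{\gamma'\text{ starts where $\gamma$ ends}\}\,J(\gamma,\gamma').
\]
Define $\cT_0$ in the same way with $J$ replaced by $1$, and let $\Pi$ be the projection on constants. Then $\cT_0\Pi=\Pi\cT_0=\Pi$, and Proposition \ref{boot}(iii) gives $\|\cT_0^n-\Pi\|_{2\to2}\le(1-\delta)^{n-1}$. Hence the resolvent of $\cT_0$ has norm at most $C$ on the set $\{|\zeta|\ge1-\delta/2,\ |\zeta-1|\ge\delta/4\}$.

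By Cauchy--Schwarz and transitivity, $\|\cT-\cT_0\|_{2\to2}\le\sqrt{\eps'}$. Integrating the resolvent of $\cT$ around the boundary of that set, we get $\cT^n=\mu^n\Pi'+O((1-\delta/2)^n)$. Here $\Pi'$ is a rank-one projection and $|\mu-1|+\|\Pi'-\Pi\|_{2\to2}\le C\sqrt{\eps'}$. The kernel of $\cT^2$ is at most $N\|M_{t_1}\|\lesssim1$. Writing $\cT^n=\cT^2\cT^{n-4}\cT^2$, we obtain the uniform estimate
\begin{equation}\label{rankone}
\cT^n(\gamma',\gamma)=\mu^n\varphi(\gamma')\varphi^*(\gamma)+O((1-\delta/2)^n).
\end{equation}
The functions $\varphi,\varphi^*$ are bounded and invariant under automorphisms, and we may assume that $\int\varphi\dd\pi=1$ and $\|\varphi-1\|_2\le C\sqrt{\eps'}$.

Put $V_j=N^{j-1}\mathbf 1\{\gamma_1,\dots,\gamma_j\text{ end at the same vertex}\}J$, which has integral at most $1$, and define
\[
\kappa_j=\int V_j\prod_{i}\varphi(\gamma_i)\dd\pi^{\otimes j}.
\]
By invariance, the bound on $\varphi-1$ also holds conditionally on the endpoint. So $\kappa_j=1+O(\sqrt\eps)+o(1)$.

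\subsubsection*{Removing the distant interactions}
Fix $n\ge4$. On each of the $j$ edges at $v$, cut off $n+1$ consecutive blocks starting from $v$, and orient them towards $v$. Call the first $n$ of them \emph{inner}, and call the last $\xi_i$. The blocks, the remaining parts of these edges and the other edges are the \emph{pieces}. Two pieces are \emph{adjacent} if they share an endpoint in the subdivided shape. Let $\mathcal R$ be the part of the embedding left after deleting the inner blocks.

We approximate the weight of the embedding by the product of the weight of $\mathcal R$, the weights of the inner blocks, and a factor $J$ at each junction which involves an inner block. Let $\Sigma$ be the sum of $\tau(S,S')$ over non-adjacent pairs of pieces with $S$ inner.

Suppose that $\Sigma<1$. Then all these pairs are disjoint, so the true and approximate weights vanish together. If they do not vanish, compare them using \eqref{cap}. The powers of $1+\beta$ agree. A cluster contributes equally to both logarithms if it hits no inner block, or if all the pieces it hits meet at one junction. Every other cluster hits a pair counted in $\Sigma$. So the logarithms differ by $O(\Sigma)$. In all cases both weights are at most the product of the weights of all the pieces, and hence they differ by $O(\Sigma)$ times this product.

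Integrate this error, and divide by $N$ for each component. If $S$ and $S'$ lie in the same component, a piece of duration at least $t_1$ lies between them, and its kernel is $O(1/N)$. So whether or not they lie in the same component, we may treat their positions as independent and uniform. Their contribution is then $O(t_1N^{1/3}\chi/N)=o(1)$.

Integrating out all of $\mathcal R$ except the $\xi_i$ now gives
\[
W_\fs(\mathbf t)=f(t_1)^{jn}\iint g(\xi)\prod_{i=1}^j\cT^n(\gamma_i,\xi_i)\,V_j(\gamma)\dd\pi^{\otimes j}(\xi)\dd\pi^{\otimes j}(\gamma)+o(1).
\]
The density $g$ is bounded, by cutting, because the $\xi_i$ lie in different components of $\mathcal R$. The same formula holds for $\fs'$, with the same $g$ and with $V_j$ replaced by $1$. By \eqref{rankone} and Proposition \ref{boot}(i),
\[
|W_\fs(\mathbf t)-\kappa_jW_{\fs'}(\mathbf t)|\lesssim(1+C\sqrt{\eps'})^{n}(1-\delta/2)^n+o(1),
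\]
with a constant independent of $n$. Letting $N\to\infty$ and then $n\to\infty$ proves \eqref{cutv}.\qed

\section{Skeletons and component sizes}\label{secsizes}
Put $L=\kappa_3^{-2/3}N^{1/3}$, so that $N=\kappa_3^2L^3$. Let $x_1\ge x_2\ge\cdots$ be the tree sizes divided by $\kappa_3L^2=\kappa_3^{-1/3}N^{2/3}$. Then $\E\sum x_i^2=\chi/L$.

\begin{prop}\label{sizes}
Assume \eqref{range} and $\chi/L\to\bar\chi(\lambda)$. Then $(x_i)\tod\cC^\lambda$ in $\ell^2$, and all moments of $\sum x_i^2$ are bounded. Moreover, for $(x_i)$ with the law of $\cC^\lambda$ and $\eta\ge0$,
\begin{equation}\label{Phi}
\E\prod_i(1+\eta x_i)e^{-\eta x_i}=e^{-\lambda\eta}\Psi_\lambda(\eta).
\end{equation}
\end{prop}

The proof occupies the next two subsections. We pass to subsequences freely.

\subsection{Moments}\label{secmom}
Let $\Psi_N(\ell)=\kappa_2f(\kappa_2L\ell)$. Let $\gamma,\gamma'$ be independent trajectories of durations $\kappa_2L\ell$ and $\kappa_2L\ell'$, with uniform starting points and laws proportional to their weights. Theorem \ref{glue} for two disjoint edges gives
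\begin{equation}\label{two}
\Psi_N(\ell+\ell')=\Psi_N(\ell)\Psi_N(\ell')\,\E\big[\mathbf 1\{\gamma\cap\gamma'=\emptyset\}e^{-I(\gamma,\gamma')}\big]+o(1).
\end{equation}
By \eqref{inter} this is $\Psi_N(\ell)\Psi_N(\ell')+O(\ell\ell')+o(1)$. For small $\ell$, $\Psi_N(\ell)$ is bounded above and below, and $\log\Psi_N(2\ell)=2\log\Psi_N(\ell)+O(\ell^2)+o(1)$. Doubling until the argument has order one shows that $\Psi_N(\ell)=1+O(\ell)+o(1)$.

Thus, by \eqref{two}, we may assume that $\Psi_N\to\Psi$ locally uniformly on $(0,\infty)$, where $\Psi$ is Lipschitz and $\Psi(0)=1$. By Proposition \ref{boot}(iv), $\Psi$ decays exponentially. Put
\[
\bar\Psi(t)=\int_t^\infty\Psi,\qquad\sm_n=\int_0^\infty\frac{\ell^{n-1}}{(n-1)!}\Psi(\ell)\dd\ell.
\]
The $\sm_n$ grow at most exponentially, and $\sm_1=\lim\chi/L$.

Fix $k_1,\dots,k_r\ge2$ and put $n=\sum(2k_j-3)$. Choose $r$ distinct trees and $k_j$ vertices in the $j$th, and apply \eqref{skel} to the subforest they span. This is an embedding of one of the $\prod(2k_j-5)!!$ shapes whose components are binary trees with $k_j$ labelled leaves. Embeddings in which some edge has length zero contribute $O(N^r\chi^{n-1})$, by cutting. The others are counted by $N^r\int W_\fs\dd\mathbf t$, up to the same error. Theorem \ref{glue} and dominated convergence give
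\begin{equation}\label{mom}
\E\sum_{i_1,\dots,i_r\text{ distinct}}\ \prod_jx_{i_j}^{k_j}\longrightarrow\sm_n\prod_j(2k_j-5)!!.
\end{equation}
In particular $\sum x_i^2$ has bounded moments. The finite measures
\[
\mu_r=\E\sum_{\text{distinct}}x_{i_1}^2\cdots x_{i_r}^2\,\delta_{(x_{i_1},\dots,x_{i_r})}
\]
on $[0,\infty)^r$ converge weakly, since the limits in \eqref{mom} are those of a measure with an exponential moment.

Let $R_1,\dots,R_r$ be independent with density $se^{-s^2/2}$, so that $\E R_1^{2l}=2^ll!$. Under the limit of $\mu_r$, the vector $(R_j\sqrt{x_j})_{j\le r}$ has the same even moments as the measure with density $\Psi(s_1+\dots+s_r)$ on $(0,\infty)^r$. So the two measures are equal.

Taking $r=1$, the limit of $\mu_1$ has no atom at zero. Therefore $(x_i)$ is tight in $\ell^2$, and any limit has the limiting measures $\mu_r$. These determine its law, because the $r$th factorial moment of $\#\{i:x_i>a\}$ is at most $a^{-2r}\sm_r$. From now on $(x_i)$ denotes this limit, whose law is determined by $\Psi$.

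For $t>0$ put $Y_t=\sum_itx_ie^{-t^2/2x_i}$. The cases $r=1,2$ above say that
\begin{equation}\label{cov}
\E Y_t=\Psi(t),\qquad\mathrm{Cov}(Y_s,Y_t)=\Psi(s+t)-\Psi(s)\Psi(t)+st\,\bar\Psi\big(\sqrt{s^2+t^2}\big).
\end{equation}

\subsection{Identifying the limit}
Mixtures of the laws $\cC^\lambda$ also satisfy \eqref{mom}. We exclude them using the positivity of $\nu$.

\begin{lemma}\label{key}
As $\ell\downarrow0$, $\Psi(2\ell)\le\Psi(\ell)^2-\sm_1\ell^2+o(\ell^2)$.
\end{lemma}

\begin{proof}
Take $\ell'=\ell$ small in \eqref{two}, and put $t=\kappa_2L\ell$. By \eqref{split}, $I(\gamma,\gamma')$ is at most $2\tau_0(\gamma,\gamma')+C|\gamma||\gamma'|\chi/N$. The first term has mean $o(1)$ and the second has second moment $O(\ell^4)$. So the expectation in \eqref{two} is at most $1-\E I(\gamma,\gamma')+O(\ell^4)+o(1)$.

Let $y,y'$ be independent uniform vertices. Cauchy--Schwarz in $L^2(\nu)$, applied to the probabilities that a cluster hits $\gamma$ and $y$, gives
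\begin{equation}\label{CS}
\E I(\gamma,\gamma')\ge\frac{(\E I(\gamma,y))^2}{\E I(y,y')}.
\end{equation}
We have $I(y,y')\le\tau(y,y')+C\tau(y,y')^2$, and $\sum_y\tau(o,y)^2\le2t_0+C\chi^2/N=o(\chi)$. So the denominator is at most $(1+o(1))\chi/N$.

For $y\notin\gamma$, \eqref{skel} gives
\[
I(\gamma,y)\ge1-\rho(y\,|\,\gamma)=\sum_{\sigma}B(\sigma)\frac{\rho(\gamma\cup\sigma)}{\rho(\gamma)},
\]
summed over paths $\sigma$ from $y$ which meet $\gamma$ only at their last vertex. Hence $Nf(t)\E I(\gamma,y)\ge\sum_n\Poi_t(n)S_n$, where $S_n$ is the total of $B(H)\rho(H)$ over all $H$ formed by an $n$-step path from $o$ and a non-trivial branch attached to it.

Given $n$ jumps, a trajectory spends mean time $t/(n+1)$ at each of its vertices. So the three-edge star $\fs$ satisfies
\[
\int_0^t\!\!\int_0^\infty W_\fs(s,t-s,s')\dd s'\dd s=\sum_n\Poi_t(n)\frac{t}{n+1}S_n+tf(t).
\]
Since $S_n\le(n+1)\chi^2$, the terms with $n<t-t^{2/3}$ are negligible. By Theorem \ref{glue}, the left side is $(1+o(1))\kappa_3\kappa_2^{-1}L^2\ell\,\bar\Psi(\ell)$. Therefore
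\[
\E I(\gamma,y)\ge(1-o(1))\frac{\kappa_3L^2}{N}\cdot\frac{\ell\,\bar\Psi(\ell)}{\Psi(\ell)}.
\]
As $N=\kappa_3^2L^3$, the right side of \eqref{CS} is asymptotically at least $\ell^2\bar\Psi(\ell)^2/(\sm_1\Psi(\ell)^2)$. This equals $\sm_1\ell^2+O(\ell^3)$.
\end{proof}

By \eqref{cov} and Lemma \ref{key}, $\Var\,Y_\ell=o(\ell^2)$. So $\mathrm{Cov}(Y_\ell,Y_t)=o(\ell)$ for each $t>0$, that is,
\[
\Psi(t+\ell)=\Psi(t)\Psi(\ell)-\ell t\,\bar\Psi(t)+o(\ell).
\]
Choosing $t$ where $\Psi$ is positive and differentiable shows that $\lambda':=\Psi'(0)$ exists. Then $\Psi'=\lambda'\Psi-t\bar\Psi$. By Lemma \ref{airy}, $\Psi=\Psi_{\lambda'}$ and $\sm_1=\bar\chi(\lambda')$, so $\lambda'=\lambda$.

It remains to recognise the law associated with $\Psi_\lambda$. Take $G=K_N$ and $p$ as in Proposition \ref{MY}, so that $\beta=1+(\lambda+o(1))N^{-1/3}$ and $\kappa_2,\kappa_3\to1$. By Harris's inequality the forest is dominated by percolation, whose expected cluster size is $O(N^{1/3})$ for this and all smaller $p$ \cite[Corollary 5.2]{JS}. So $\beta\le\beta_K$ for some $K$. Since $\|P\tau\|=\chi/(N-1)$, \eqref{short} shows that \eqref{range} holds for some $K$, and that $\Psi(\ell)=e^{\lambda\ell}(1-O(\ell^2))$. Thus $\Psi=\Psi_\lambda$, and the law is that of $\cC^\lambda$.

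Finally, let $\rho_n$ be the value of $\rho$ on $n$-sets in $K_N$, and put $t=\eta N^{1/3}$. The left side of \eqref{Phi} is the limit of
\[
e^{-t}\sum_n\binom Nn(t/N)^n\rho_n=\sum_n\Poi_t(n)\rho_n+o(1),
\]
while $f(t)=\sum_n\Poi_t(n)\beta^n\rho_{n+1}+o(1)$. Both sums concentrate on $n\sim t$, where $\beta^n\to e^{\lambda\eta}$. This proves \eqref{Phi}, and Proposition \ref{sizes}.\qed

\subsection{Proof of Theorem \ref{thmb}}\label{secwindow}
We must find how the parameter in Proposition \ref{sizes} depends on $\beta$. The following estimate, proved in Section \ref{secslope}, covers only the lower end of the window.

\begin{lemma}\label{slope}
There is $K_0=K_0(d,C_0)\in(0,1)$ such that, for large $N$ and $\beta\in[\frac12,\beta_{K_0}]$,
\[
\big|\beta\chi'(\beta)/\chi^2-1\big|\le C(\eps+\chi^3/N)+1/\chi\le\tfrac12+1/\chi.
\]
\end{lemma}

Put $\beta_0=\beta_{K_0}$ and $\beta(s)=\beta_0\exp(sN^{-1/3})$. By the lemma, $N^{1/3}/\chi(\beta(s))$ has order $1+|s|$ for fixed $s\le0$. Let $p_0=\beta_0/(1+\beta_0)$. We work along a subsequence on which $\eps$ converges and $p_0\to\bar p$. For clusters define
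\[
X=\frac{\sv}{(1+\beta_0)N^{2/3}},\qquad Y=\frac{\sa-p_0\sv}{N^{1/3}},\qquad\cL_N(s,\zeta)=\nu_{\beta_0}\big[X^2e^{sY-\zeta X}\big].
\]
Taylor expansion of $\log(1+\beta(s)+h)$ shows that, for $h=\eta N^{-2/3}$,
\begin{equation}\label{tilt}
\nu_{\beta(s),h}=e^{sY-\zeta X}\nu_{\beta_0},\qquad\zeta=\eta+\bar ps^2/2+o(1).
\end{equation}
Let $\Phi_N(\eta)=\E\prod_T(1+h|T|)e^{-h|T|}$ at $\beta(s)$. Differentiating \eqref{field} twice and using $\nu[\sv]=\beta N$, we get
\[
-(\log\Phi_N)''(\eta)=(1+o(1))\cL_N(s,\zeta)+o(1).
\]

Suppose that $s_N\to s$, that $\beta(s_N)$ satisfies \eqref{range}, and that $\kappa_3^{1/3}\to\kappa$ and $\chi/L\to\bar\chi(\Lambda)$ there. The product in $\Phi_N$ and its $\eta$-derivatives are continuous on $\ell^2$, and are bounded by polynomials in $\sum x_i^2$. So Proposition \ref{sizes} and Lemma \ref{airy}(ii) give, for $\zeta>\bar ps^2/2$,
\begin{equation}\label{Llim}
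\cL_N(s_N,\zeta)\to\kappa^{-2}\,\Theta\Big(\Lambda,\frac{\zeta-\psi}{\kappa}\Big),\qquad\psi:=\frac{\bar ps^2}2-\frac{\kappa\Lambda^2}4.
\end{equation}
By Lemma \ref{airy}(iii), as $\zeta\to\infty$ this limit is
\begin{equation}\label{Lexp}
\tfrac12\kappa^{-3/2}\zeta^{-1/2}\Big(1+\frac{\psi}{2\zeta}+O(\zeta^{-3/2})\Big).
\end{equation}
So the limit determines $\kappa$ and $\psi$, and then $\Lambda$ by the monotonicity of $\Theta$.

\subsubsection*{The window has no end}
We claim that for every $S$ there is $K$ such that \eqref{range} holds at $\beta(s)$ for all $|s|\le S$ and large $N$. For $s\le0$ this is Lemma \ref{slope}. If the claim fails, then for each large $K$ there is a subsequence along which $N^{-1/3}\chi(\beta(s))$ first leaves $(1/K,K)$ at some $s_N\in[0,S]$. There \eqref{Llim} applies, with $|\Lambda|\to\infty$ as $K\to\infty$. For $\zeta\ge S^2+1$, Lemma \ref{airy}(iii) gives
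\[
\lim\cL_N(s_N,\zeta)\le C(|\Lambda|^{-1}+\zeta^{-2}).
\]
On the other hand $\cL_N$ is log-convex in $s$, so $\cL_N(s_N,\zeta)\ge\cL_N(0,\zeta)^{1+s_N}\cL_N(-1,\zeta)^{-s_N}$. For large $\zeta$ the limit inferior of this is at least $c_S\zeta^{-1/2}$, with $c_S>0$ independent of $K$. Choosing $\zeta$ large and then $K$ large gives a contradiction.

\subsubsection*{The parameter is affine}
The Laplace transforms $\cL_N$ are now locally bounded on the set where $\mathrm{Re}\,\zeta>\bar p(\mathrm{Re}\,s)^2/2$. By Montel's theorem we may assume that they converge there to an analytic function $\cL$. It follows that $\kappa(s)$, $\Lambda(s)$ and $\psi(s)$ are defined for every real $s$, as limits along any $s_N\to s$.

By \eqref{Lexp}, $\kappa(s)^{-3/2}=\lim_{\zeta\to\infty}2\sqrt\zeta\,\cL(s,\zeta)$ is convex. It is bounded on $\R$, so $\kappa$ is constant. Next,
\[
\psi(s)=\lim_{\zeta\to\infty}2\zeta\big(2\kappa^{3/2}\sqrt\zeta\,\cL(s,\zeta)-1\big).
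\]
Therefore $\psi(s+a)-2\psi(s)+\psi(s-a)$ is a non-negative convex function of $s$ for each $a$, since this holds for $e^{sY}$ in place of $\psi$. If one of these functions were not constant, it would grow at least linearly in one direction, and $\psi$ would grow at least cubically along a sequence. But $\psi(s)\le\bar ps^2/2$. So $\psi$ and $\Lambda^2$ are polynomials of degree at most two.

By Lemma \ref{slope}, $\kappa^2/\bar\chi(\Lambda(s))=(1+O(\eps)+o(1))|s|$ as $s\to-\infty$. So by Lemma \ref{airy}(i), $\Lambda(s)<0$ for very negative $s$, and
\[
\Lambda(s)^2=A^2(s-s_0)^2+A',\qquad A=1+O(\sqrt\eps),\quad A'\ge0.
\]
Fix a large disc in the $s$-plane. As $u(z)\sim\sqrt z$ near the positive axis, we may take $\zeta$ so large that the identity
\[
\cL(s,\zeta)=\kappa^{-2}\Theta\big(\Lambda(s),(\zeta-\psi(s))/\kappa\big)
\]
continues analytically from very negative $s$ along any path in the disc which avoids the branch points of $\Lambda$. If $A'>0$, going once around a zero of $\Lambda^2$ shows that $\Theta$ is unchanged when $\Lambda$ is replaced by $-\Lambda$. This contradicts Lemma \ref{airy}(iii). So $A'=0$. Continuing along the real axis and using Lemma \ref{airy}(iii) again, we find that $\Lambda(s)=A(s-s_0)$ for all $s$.

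To conclude, let $\kappa_N$ be the value of $\kappa_3^{1/3}$ at $\beta_0$. Let $\beta^{(\lambda)}$ be the smallest $\beta$ with $\chi(\beta)=\bar\chi(\lambda)N^{1/3}/\kappa_N^2$, and put $\beta_c=\beta^{(0)}$ and $w_N=N^{1/3}(\beta^{(1)}/\beta_c-1)$. Along our subsequence $\beta^{(\lambda)}=\beta(s_0+\lambda/A+o(1))$ and $w_N\to1/A$. So Proposition \ref{sizes} gives the limits in Theorem \ref{thmb}. Every subsequence has a further subsequence of this kind, so they hold along the whole sequence. We have also obtained the estimates on $\kappa_N$ and $w_N$, and that on $\beta_c$ follows from Proposition \ref{boot}(i) and the bound $\chi\le1/(1-\beta)$. The estimates on $v_N$ and $m_c$ are proved in Section \ref{seclift}.\qed

\section{Detailed calculations}\label{seccalc}
We will use repeatedly that
\begin{equation}\label{int}
\int_0^\infty(1+t^2)\min(D^{-1},t^{-\alpha})\dd t\le C\eps.
\end{equation}

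\subsection{Proof of Proposition \ref{boot}}\label{secboot}
We use two nested continuity arguments. For a large constant $C_1$ chosen below, suppose that $\beta\in[\frac12,\beta_K]$ satisfies
\begin{equation}\label{outer}
\beta\le2,\qquad f(t)\le3\quad\text{and}\quad\|c_t\|\le6C_1t^{-\alpha}\quad\text{for }t\le t_0.
\end{equation}
This holds at $\beta=\frac12$, where $f(t)\le e^{-t/2}$. We will improve all three inequalities strictly, so that by continuity \eqref{outer} holds up to $\beta_K$. Under \eqref{outer} we have $\|\tau_1\|\le6C_1\chi/N$. Conditioning on the first jump shows that the off-diagonal entries of $c_t$ are at most $6/D$ for $t\le t_0$.

Put $q(t)=t^{-\alpha}+1/N$ and $T=\theta N^{1/3}$, where $\theta=\theta(K)$ is small. Let $t_*\le T$ be maximal such that
\begin{equation}\label{inner}
f(s)f(t)\le2f(s+t),\qquad\|M_t\|\le C_1q(t)\qquad\text{for }s,t\le t_*.
\end{equation}
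We first improve \eqref{inner} strictly, which shows that $t_*=T$.

\subsubsection*{The kernels almost form a semigroup}
For a kernel $Q$ and a fixed function $\phi$ on $V$, put $\cE(Q)=\frac12\sum_{x,y}Q(x,y)(\phi(x)-\phi(y))^2$. If $|Q|=1$, this is $\langle\phi,(\Id-Q)\phi\rangle$. By Minkowski's inequality, $\sqrt\cE$ is subadditive over products of such kernels. Let $\cE_v^*$ be the maximum of $\cE(P)$ and $\sup_{t\le v}\cE(M_t)$.

For $s,t\le v\le t_*$, let $R=(c_sc_t-c_{s+t})/(f(s)f(t))\ge0$. Two trajectories $\gamma,\gamma'$ joined at $z$ lose at most a fraction $\tau(\gamma\setminus z,\gamma'\setminus z)$ of their weight, by \eqref{inter}. Cut $\gamma$ where it leaves a marked vertex, and $\gamma'$ where it enters one. Using \eqref{inner}, we get
\[
R\le16\int_0^s\!\!\int_0^tM_{s-s'}\,(Q\circ\tau)\,M_{t-t'}\dd t'\dd s',\qquad Q=PM_{s'}M_{t'}P,
\]
where $\circ$ is the entrywise product.

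Write $\tau=\int_0^{t_0}c_j\dd j+\tau_1$. If $j\le\max(s',t')$, bound $Q\circ c_j$ by $\|Q\|c_j$. Otherwise bound it by $Q$ times the largest entry of $c_j$. For $\cE$ only off-diagonal entries matter, and for the mass we may also use $\|Q\|\le1/D$. As $\cE(Q)\le16\cE_v^*$, both $|Q\circ c_j|$ and $\cE(Q\circ c_j)/\cE_v^*$ are at most
\[
CC_1\min\big(D^{-1},q(\max(s',t',j))\big).
\]
For $Q\circ\tau_1$ the corresponding bound is $CC_1\chi/N$. Integrating with \eqref{int}, we obtain
\begin{equation}\label{semi}
|R|\le r(v),\qquad\cE(R)\le r(v)\cE_v^*,\qquad\text{where }r(v)=CC_1\big(\eps+Kv^2N^{-2/3}\big).
\end{equation}
Once $C_1$ is fixed, $r:=r(T)$ can be made as small as we like by the choice of $D_0$ and $\theta$. Since $M_sM_t=(1-|R|)M_{s+t}+R$, it follows that
\begin{equation}\label{semi2}
f(s+t)\ge(1-r(v))f(s)f(t),\qquad M_{s+t}\le\frac{M_sM_t}{1-r},\qquad\cE(M_sM_t)\le\cE(M_{s+t})+r\cE^*_v.
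\end{equation}
This improves the first part of \eqref{inner}. Also $M_t$ is within $2r$ of $M_{t/2}^2$ in operator norm, so its spectrum lies in $[-\frac12,1]$.

\subsubsection*{Counting slow modes}
In this step $C$ and $c$ do not depend on $C_1$. For $t\in[1,2]$, trajectories with one jump give $M_t\ge cP$ entrywise, so $\cE(M_t)\ge c\cE(P)$.

Now let $1\le t\le t_*$ and $s\le t$. The bound on the spectrum gives $\cE(M_s)\le2\cE(M_s^2)$. The inequality $\langle M_s\phi,M_{t-s}\phi\rangle\le\frac12(\|M_s\phi\|_2^2+\|\phi\|_2^2)$ gives $\cE(M_s^2)\le2\cE(M_sM_{t-s})$. So by \eqref{semi2},
\[
\cE(M_s)\le4\cE(M_t)+4r\cE_t^*.
\]
Taking the supremum over $s$ and using $\cE(P)\le C\cE(M_1)$, we get $\cE_t^*\le C\cE(M_t)$. Then \eqref{semi2} yields the inequality of quadratic forms
\[
\Id-M_{2t}\ \succeq\ (2-Cr)(\Id-M_t)-(\Id-M_t)^2.
\]
Let $e_k(t)$ and $e_k$ be the eigenvalues of $\Id-M_t$ and $\Id-P$ in increasing order. For small $r$ and $e\in[0,\frac32]$ we have $(2-Cr)e-e^2\ge\min((2-2\delta)e,\delta)$. The min-max principle gives $e_k(2t)\ge\min((2-2\delta)e_k(t),\delta)$. Iterating from $[1,2]$, we find that
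\[
e_k(t)\ge\min\big(c\,t^{2\alpha/d}e_k,\ \delta\big),\qquad1\le t\le t_*.
\]
By \eqref{H}, the number of $k\ge2$ with $e_k\le a$ is at most $CNa^{d/2}$. Hence, apart from the constant mode,
\begin{equation}\label{count}
M_t\text{ has at most $CNt^{-\alpha}$ eigenvalues of modulus greater than }1-\delta.
\end{equation}

Fix an even $n$ with $8n^\alpha(1-\delta)^{n-2}\le1$, and let $n\le t\le t_*$. The largest entry of an invariant positive semidefinite kernel is its trace divided by $N$. So by \eqref{semi2} and \eqref{count}, if $(1-r)^{-n}\le2$ then
\[
\|M_t\|\le\frac2N\,\mathrm{tr}\,M_{t/n}^n\le2\Big(\frac1N+C(t/n)^{-\alpha}+(1-\delta)^{n-2}\|M_{t/n}\|\Big)\le\big(Cn^\alpha+\tfrac14C_1\big)q(t).
\]
For $t\le n$ we have $\|M_t\|\le1\le n^\alpha q(t)$. Choosing $C_1$ large gives $\|M_t\|\le\frac12C_1q(t)$ for all $t\le t_*$. So $t_*=T$, and part (iii) follows from \eqref{semi2} and \eqref{count}.

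\subsubsection*{The total weight}
By submultiplicativity and Jensen's inequality, $\log f(t)\le\frac2t\int_0^t\log f\le2\log(\chi/t)$. Let $t\le v\le T$, and choose $k$ with $v<2^kt\le2v$. By \eqref{semi2},
\[
(1-r(v))f(t)\le f(2^kt)^{2^{-k}}\le(KN^{1/3}/v)^{2t/v}.
\]
With $v=N^{1/3}/\log N$ this gives $f(t)\le1+C\eps+o(1)$ for $t\le t_1$. With $v=T$ it bounds $f$ on $[0,T]$. Together with $f(t)\le(\chi/t)^2$ and submultiplicativity, this proves (iv).

For $t\le t_0$ we now have $f(t)\le2$ and $\|c_t\|\le2C_1q(t)\le4C_1t^{-\alpha}$. Finally $\|P\tau\|\le C\eps+o(1)$ by \eqref{int}, so \eqref{short} at $t=1$ gives $\beta\le1+C\eps+o(1)$. This improves \eqref{outer} and completes the proof.\qed

\subsection{Proof of Lemma \ref{slope}}\label{secslope}
Put $\Delta=\eps+\chi^3/N$, which is small if $K_0$ is small. We will use the following \emph{triangle bound}. If a product of kernels has three factors $\tau$, then its largest entry is at most $C$ times the product of the masses of the other factors. If one of those is $P$, we may replace $C$ by $C\Delta$. To see this, use \eqref{split}. Terms containing $\tau_1$ give $C\chi^3/N$. In the remaining term, apply Proposition \ref{boot}(ii) to the longest of the three times and use \eqref{int}. As $\tau\ge\Id$, the bound also applies with fewer factors $\tau$.

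For $x\notin A$ let $g(A,x)=\beta\,\partial_\beta\log\rho(x\,|\,A)$. We will find a kernel $\Gamma$ with $|\Gamma|\le C$ such that
\begin{equation}\label{twoarm}
|g(A,x)|\le\sum_{a\in A}(\tau\Gamma\tau)(x,a).
\end{equation}
This is enough. Indeed, summing over self-avoiding paths from $o$,
\[
\beta\chi'+\chi=\sum_\gamma B(\gamma)\rho(\gamma)\Big(|\gamma|+\sum_{i\ge1}g\big(\gamma[0,i),\gamma_i\big)\Big).
\]
The first term counts pairs of paths joined at a marked vertex. By \eqref{inter} and cutting, it lies between $\chi^2(1-C(P\tau\tau P\tau)(o,o))$ and $\chi^2$. By \eqref{twoarm} and cutting, the second has modulus at most $C\chi^2(P\tau\tau\Gamma\tau)(o,o)$. Both errors are at most $C\Delta\chi^2$.

\subsubsection*{A linear recursion}
List the vertices of a polymer through $x$ in order, as $\omega_0=x,\omega_1,\dots$. Define a positive nilpotent operator on functions of $(A,x)$ by
\[
\cP\phi(A,x)=\sum_{\omega\ni x}B(\omega)\rho(\omega\,|\,A)\sum_{i\ge1}\phi\big(A\cup\omega[0,i),\omega_i\big).
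\]
Divide \eqref{rec} by $\rho(A\cup x)$ and differentiate in $\beta$. This gives
\begin{equation}\label{grec}
g=\cP g-\beta\rho(x\,|\,A)+\sum_{\omega\ni x}a(\omega)B(\omega)\rho(\omega\,|\,A).
\end{equation}

To bound the Green function of $\cP$, fix $z$ and put $\rho_h(A)=\rho(A)+h\rho(A\cup z)\mathbf 1\{z\notin A\}$. Then $\rho_h$ satisfies \eqref{rec} with $1+\beta+h\mathbf 1\{x=z\}$ in place of $1+\beta$. Differentiating at $h=0$ shows that $\phi(A,x)=\rho(z\,|\,A)-\rho(z\,|\,A\cup x)$ satisfies $\phi=\cP\phi+\mathbf 1\{x=z\}\rho(z\,|\,A)$. By \eqref{inter}, $\phi\le\tau(x,z)$. So from any state $(A,x)$, the total $\cP$-weight of all chains of steps ending at the vertex $z$ is at most $3\tau(x,z)$.

Now compare $g(A\cup S,z)$ with $g(S,z)$, using \eqref{grec} for both. By \eqref{inter}, their difference satisfies the recursion for the first, with a source of modulus at most $\sum_y\sigma(S,z;y)\tau(y,A)$, where
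\[
\sigma(S,z;y)=\beta\mathbf 1\{y=z\}+\sum_{\omega\ni z,y,\ \omega\cap S=\emptyset}B(\omega)\rho(\omega)\Big(|\omega|+\sum_{i\ge1}\big|g\big(S\cup\omega[0,i),\omega_i\big)\big|\Big).
\]
The weights of $\cP$ decrease as the set grows, and $g(\emptyset,x)=0$. Hence
\[
|g(A,x)|\le\sum_{a\in A}U(x,a),\qquad U=H\tau,\qquad H(x,y)=\sum_{n\ge0}\big(\cP^n\sigma(\cdot\,;y)\big)(\emptyset,x).
\]
The point is that $H$ is an invariant kernel which does not depend on $A$.

\subsubsection*{Closing the estimate}
Insert this bound into $\sigma$. It produces terms $U(\omega_i,a)$, where $a$ lies either in $\omega[0,i)$ or in the polymer $\omega'$ of an earlier step. In the second case that step goes from some $z'$ to some $z''\ne a$. Bounding the rest of the chain by the Green function, we get $H\le\tau\Gamma$ with $\Gamma=C(\Gamma_0+\Gamma_1+\Gamma_2)$. Here, writing $w(\omega)=B(\omega)\rho(\omega)$,
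\begin{align*}
\Gamma_0&=\Id+Q,\qquad Q(z,y)=\sum_{\omega\ni z,y}w(\omega)|\omega|,\\
\Gamma_1(z,y)&=\sum_{\omega\ni z,y}w(\omega)\sum_{b\ne a\in\omega}U(b,a),\\
\Gamma_2(z',y)&=\sum_{\omega'\ni z'}w(\omega')\sum_{z''\ne a\in\omega'}\ \sum_z\tau(z'',z)\sum_{\omega\ni z,y}w(\omega)\sum_{b\in\omega}U(b,a).
\end{align*}
In particular $U\le\tau\Gamma\tau$, which is \eqref{twoarm}. It remains to bound $|\Gamma|$.

Dimers contribute at most $C(\Id+P)$ to $Q$. By cutting, cycles contribute a kernel of mass at most $C(\tau^3P)(o,o)\le C\Delta$. So $|\Gamma_0|\le C$, and the off-diagonal part $Q'$ of $Q$ is at most $CP$ plus a kernel of mass $C\Delta$. By transitivity and the triangle bound,
\[
|\Gamma_2|=N^{-1}\,\mathrm{tr}(Q'\tau QU)\le C\Delta|\Gamma|.
\]
Again by transitivity, $|\Gamma_1|=\sum_{a\ne o}U(o,a)\sum_{\omega\ni o,a}w(\omega)|\omega|^2$. Dimers contribute at most $C(UP)(o,o)$. A cycle splits into two arcs $\gamma,\gamma'$ between $o$ and $a$, with $|\gamma|\ge|\gamma'|$ say. Then $|\omega|^2\le4|\gamma|^2$, and $\rho(\omega)\le3\rho(\gamma)\rho(\gamma')$ by \eqref{sub}. So cycles contribute at most $C\|\tau^3\|(U\tau P)(o,o)$, and $|\Gamma_1|\le C\Delta|\Gamma|$.

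Thus $|\Gamma|\le C+C\Delta|\Gamma|$. Since $|\Gamma|$ is finite and $\Delta$ is small, $|\Gamma|\le C$.\qed

\section{Regularity of $\Psi_\lambda$ and $\Theta$}\label{secairy}
We prove Lemma \ref{airy}. The Airy equation gives $u'=u^2-z$. The Hadamard product gives $u'(z)=\sum_j(z-a_j)^{-2}$, where $a_j<0$ are the zeros of $\Ai$. So for $z>0$ we have $u'>0$, $u>\sqrt z$ and $0<-u''\le2u'/z$. Since $2uu'=1+u''<1$, we get $u'<\frac12z^{-1/2}$. Substituting back gives $u=\sqrt z+O(1/z)$ and $u'=\frac12z^{-1/2}+O(z^{-2})$. The derivative of $u(\lambda^2/4)-\lambda/2$ is $(\lambda u'(\lambda^2/4)-1)/2<0$, and (i) follows.

For (ii), the function $\bar\Psi(t)=\int_t^\infty\Psi$ solves $\bar\Psi''=\lambda\bar\Psi'+t\bar\Psi$. So $e^{-\lambda t/2}\bar\Psi(t)$ solves the Airy equation in $z=t+\lambda^2/4$. As $\bar\Psi$ is bounded, it is a multiple of $e^{\lambda t/2}\Ai(z)$, and $\bar\Psi'(0)=-1$ fixes the multiple. The stated formulae follow by differentiation.

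For (iii), the last two terms of $\Theta$ are positive and strictly increasing in $\lambda$. By concavity, $u(z)-\lambda/2\ge u(z)-u(\lambda^2/4)\ge tu'(z)$. So their sum is at most $t^{-2}+2/(tz)\le3t^{-2}$.\qed

\section{Lifting from $F(G,\beta)$ to $F(G,m)$}\label{seclift}
We keep the notation of Section \ref{secwindow}, and take $\beta=\beta(s)$ with $s$ bounded. Call an edge \emph{allowed} if it joins two different trees of $F$. Let $R$ be $\beta/D$ times the number of allowed edges.

\begin{lemma}\label{var}
We have $\E|F|=(\frac12+O(\eps)+o(1))N$ and $\Var\,R=O(N)$. There are numbers $\sigma_N^2=\frac12+O(\eps)+o(1)$ such that $\Var\,|F|=(\sigma_N^2+o(1))N$, uniformly for bounded $s$.
\end{lemma}

\begin{proof}
Adding an allowed edge shows that $\E|F|=\E R=\frac12\beta N(1-(P\tau)(o,o))$, which gives the first claim. Adding two edges shows that $\E R^2=\E|F|(|F|-1)+\Sigma$. Here $\Sigma$ is the contribution of pairs of allowed edges which are equal or which together close a cycle. By \eqref{skel}, cutting, \eqref{split} and \eqref{int},
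\[
0\le\Sigma\le CN/D+CN(\tau^2P)(o,o)\le(C\eps+o(1))N.
\]
Thus $\Var\,R=\Var\,|F|-\E|F|+\Sigma$. Next, differentiate \eqref{field} at $h=0$ twice in $\log\beta$. With $p(s)=\beta/(1+\beta)$ and $\nu[\sv]=\beta N$, we get
\[
\Var\,|F|=Np(s)-\nu\big[(\sa-p(s)\sv)^2\big]\le Np(s).
\]
Together these give $\Var\,R=O(N)$ and $\Var\,|F|=(\frac12+O(\eps)+o(1))N$.

It remains to show that $V_N(s)=N^{-1}\nu[(\sa-p(s)\sv)^2]\in[0,1]$ is asymptotically constant. The second and fourth derivatives of $\log\Phi_N$ at zero are bounded, by Proposition \ref{sizes}, so $\nu[X^2+X^4]=O(1)$. Since $\sa-p(s)\sv=N^{1/3}(Y+O(X))$, it follows that $V_N(s)=N^{-1/3}\nu[Y^2]+o(1)$.

By \eqref{tilt} at $s\pm1$, we have $\nu[X^2e^{|Y|-aX}]=O(1)$ for some bounded $a$. As $Y^2\lesssim X^2+e^{|Y|-aX}$, this gives $\nu[X^2Y^2]=O(1)$. So $\nu[XY^2]=O(N^{1/6})$ by Cauchy--Schwarz. Therefore, for any fixed $\zeta>\bar ps^2/2$,
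\[
V_N(s)=N^{-1/3}\nu_{\beta_0}\big[Y^2e^{sY-\zeta X}\big]+o(1).
\]
The main term is convex in $s$. So every subsequential limit of $V_N$ is convex and bounded on $\R$, and hence constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmm}]
Let $m_c$ be the value of $\E|F|$ at $\beta_c$, and let $v_N=2\sigma_N^2w_N$. The derivative of $\E|F|$ in $\log\beta$ is $\Var\,|F|$. So by Lemma \ref{var}, given $m$ as in the theorem, we can choose $\beta$ as in Theorem \ref{thmb} with $\E|F|=m$.

Let $x_i$ be the tree sizes multiplied by $\kappa_NN^{-2/3}$. The power sums $\sum_ix_i^k$, $k\ge2$, embed the non-increasing non-negative sequences of $\ell^2$ homeomorphically in $\R^{\mathbb N}$. So it is enough to consider test functions $\phi(F)$ which are non-negative, Lipschitz, compactly supported functions of the power sums with $2\le k\le k_0$. Let $\bar\phi$ be the mean of $\phi$ under $\cC^\lambda$. Put $\pi_j=\Prob(|F|=j)$ and $\phi_j=\E[\phi\mid|F|=j]$. We must show that $\phi_m\to\bar\phi$.

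Let $S=(|F|-m)/\sqrt N$, and pass to a subsequence with $\sigma_N\to\sigma$. Tilting by $e^{tS}$ multiplies $\beta$ by $e^{t/\sqrt N}$, which does not change $\lambda$. So Lemma \ref{var} and Theorem \ref{thmb} give, for all real $t$,
\[
\E e^{tS}\to e^{\sigma^2t^2/2},\qquad\E[\phi e^{tS}]\to\bar\phi\,e^{\sigma^2t^2/2}.
\]
Fix $a\in(0,1)$ and let $\mathcal I=[m,m+a\sqrt N]$. It follows that $\Prob(|F|\in\mathcal I)\le Ca+o(1)$ and $\E[\phi\mid|F|\in\mathcal I]\to\bar\phi$.

The numbers of independent sets of each size in a matroid form a log-concave sequence \cite{AHK}. So $(\pi_j)$ is unimodal, and the Gaussian limit of $S$ implies that $\pi_j\ge cN^{-1/2}$ for $|j-m|\le2\sqrt N$.

Write $\nabla_e\phi=\phi(F+e)-\phi(F)$ for allowed $e$, and $\E_j$ for expectation given $|F|=j$. Counting forests with $j+1$ edges and one marked edge gives
\[
(j+1)\pi_{j+1}(\phi_{j+1}-\phi_j)=\pi_j\,\E_j\Big[(R-\E R)(\phi-\phi_j)+\frac\beta D\sum_{e\text{ allowed}}\nabla_e\phi\Big].
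\]
If $e$ joins trees $T\ne T'$, then $|\nabla_e\phi|\lesssim|T||T'|N^{-4/3}$, because $\phi$ has compact support. By \eqref{skel} and cutting, $\E[|T||T'|;e\text{ allowed}]\le\chi^2$. Summing over $j\in\mathcal I$, and using Cauchy--Schwarz and Lemma \ref{var}, we get
\[
\sqrt N\sum_{j\in\mathcal I}|\phi_{j+1}-\phi_j|\lesssim\sqrt{\Var\,R\cdot\Prob(|F|\in\mathcal I)}+N^{-1/3}\chi^2\lesssim\big(\sqrt a+o(1)\big)\sqrt N.
\]
Hence $\limsup|\phi_m-\bar\phi|\lesssim\sqrt a$, and we let $a\downarrow0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHK} K. Adiprasito, J. Huh and E. Katz. Hodge theory for combinatorial geometries. \emph{Ann. of Math.} 188 (2018).
\bibitem{A93} D. Aldous. The continuum random tree III. \emph{Ann. Probab.} 21 (1993).
\bibitem{A97} D. Aldous. Brownian excursions, critical random graphs and the multiplicative coalescent. \emph{Ann. Probab.} 25 (1997).
\bibitem{BCH} R. Bauerschmidt, N. Crawford and T. Helmuth. Percolation transition for random forests in $d\ge3$. arXiv:2107.01878.
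\bibitem{BCHS} R. Bauerschmidt, N. Crawford, T. Helmuth and A. Swan. Random spanning forests and hyperbolic symmetry. arXiv:1912.04854.
\bibitem{BH} R. Bauerschmidt and T. Helmuth. Spin systems with hyperbolic symmetry: a survey. arXiv:2109.02566.
\bibitem{BBC} F. Bencs, M. Borb\'enyi and P. Csikv\'ari. Random cluster model on locally tree-like graphs for all non-negative $q,w$. arXiv:2612.19358.
\bibitem{BBN} A. Blanc-Renaudie, N. Broutin and A. Nachmias. The scaling limit of critical hypercube percolation. arXiv:2401.16365.
\bibitem{BN} A. Blanc-Renaudie and A. Nachmias. Critical percolation on the discrete torus in high dimensions. arXiv:2512.19672.
\bibitem{BCHSS} C. Borgs, J. Chayes, R. van der Hofstad, G. Slade and J. Spencer. Random subgraphs of finite graphs I: the scaling window under the triangle condition. arXiv:math/0401069.
\bibitem{CC} A. Contat and N. Curien. Parking on Cayley trees and frozen Erd\H os--R\'enyi. arXiv:2107.02116.
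\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.
\bibitem{Easo} P. Easo. The wired arboreal gas on regular trees. arXiv:2108.04335.
\bibitem{He} T. Helmuth. Loop-weighted walk. \emph{Ann. Inst. Henri Poincar\'e D} 3 (2016).
\bibitem{JS} S. Janson and J. Spencer. A point process describing the component sizes in the critical window of the random graph evolution. \emph{Combin. Probab. Comput.} 16 (2007).
\bibitem{LL} J. Leake and A. Li. Beyond the Bochner method: optimal spectral gaps for block dynamics of spin systems like the $O(N)$ model. arXiv:2611.05228.
\bibitem{LP} T. {\L}uczak and B. Pittel. Components of random forests. \emph{Combin. Probab. Comput.} 1 (1992).
\bibitem{MY} J. Martin and D. Yeo. Critical random forests. arXiv:1709.07514.
\bibitem{PR} Y. Peres and D. Revelle. Scaling limits of the uniform spanning tree and loop-erased random walk on finite graphs. arXiv:math/0410430.
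\bibitem{Pu} K. Purbhoo. Negative correlation for spanning forests. arXiv:2612.21051.
\bibitem{RX} G. Ray and B. Xiao. Forests on wired regular trees. arXiv:2108.04287.
\bibitem{SS} A. Scott and A. Sokal. The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma. \emph{J. Stat. Phys.} 118 (2005).
\bibitem{Sh} J. Shearer. On a problem of Spencer. \emph{Combinatorica} 5 (1985).
\end{thebibliography}
\end{document}
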